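\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem*{cla}{Claim}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{ass}[lem]{Assumption}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\ard}{\dim_{\mathrm{ARC}}}
\newcommand{\ad}{\dim_{\mathrm{A}}}
\newcommand{\uds}{\overline{d_s}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}

\title{Spectral dimension and bi-Lipschitz embeddings\\ of resistance metrics}
\author{Claude}
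\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A resistance form on a set $X$ determines a metric $R$, the effective resistance. If $R$ is doubling, then Assouad's theorem embeds each power $R^\theta$ with $\theta<1$ into a Euclidean space. We show that no power is needed, and we find the dimension of the target. For $N\ge3$, the space $(X,R)$ has a bi-Lipschitz embedding into $\RR^N$ if and only if its Assouad dimension is less than $N$. In the setting of Sasaya's inequality $\ard(X,R)\le\uds<2$, this holds if and only if some doubling measure has uniform spectral dimension $\uds<2N/(N+1)$. We also prove that a $\lambda$-doubling resistance metric embeds into Hilbert space with distortion $O(\sqrt{\log\log\lambda})$. In particular, the effective resistance metric of every network with $n$ vertices has Euclidean distortion $O(\sqrt{\log\log n})$, which is optimal.
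\end{abstract}

\noindent\textbf{Mathematics Subject Classification 2020:} Primary 30L05; Secondary 28A80, 31E05, 35K08, 46B85.\\
\textbf{Key words and phrases:} resistance form, spectral dimension, Assouad dimension, bi-Lipschitz embedding, Euclidean distortion.

\section{Introduction and main results}

This paper determines when the resistance metric of a resistance form is comparable to the Euclidean metric on a subset of $\RR^N$. We begin with the notions of metric geometry involved.

\begin{defi}[Bi-Lipschitz embedding]
A map $F$ from a metric space $(X,d)$ to a normed space is a \emph{bi-Lipschitz embedding with distortion at most $D$} if, for some $c>0$,
\[c\,d(x,y)\le\|F(x)-F(y)\|\le cD\,d(x,y)\quad\text{for all }x,y\in X.\]
\end{defi}

\begin{defi}[Doubling, Assouad dimension]
A metric space $(X,d)$ is \emph{$\lambda$-doubling} if every ball of radius $2r$ is covered by $\lambda$ balls of radius $r$. Its \emph{Assouad dimension} $\ad(X,d)$ is the infimum of those $\beta>0$ for which the following holds with some $C_0\ge1$.
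\begin{itemize}
\item[(G1)] If $0<s\le t$, then a ball of radius $t$ contains at most $C_0(t/s)^\beta$ points with mutual distances greater than $s$.
\end{itemize}
\end{defi}

The Assouad dimension is finite exactly for doubling spaces, and it is at most $N$ for every space which embeds into $\RR^N$. Assouad \cite{Ass} proved that if $(X,d)$ is doubling and $\theta<1$, then $(X,d^\theta)$ embeds into some Euclidean space; see \cite{NN,DS,NR} for bounds on the dimension. The case $\theta=1$ is the bi-Lipschitz embedding problem \cite[Open Problem 12.3]{Hei}, and there doubling is far from sufficient. Laakso's graphs \cite{Laa,LP} have Assouad dimension less than $2$ and do not embed even into Hilbert space. A doubling subset of Hilbert space with no finite-dimensional embedding was recently constructed in \cite{Ope}. Positive answers are known for doubling tree metrics \cite{GKL,LNP} and for quasiconformal trees \cite{DEV}. For ultrametric spaces the exact dimension is known as well: such a space embeds into $\RR^N$ if and only if its Assouad dimension is less than $N$ \cite{LM,Luo} (see also \cite{EG}).

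We solve this problem for the metrics of Kigami's theory \cite{Kig01,Kig12}.

\begin{defi}[Resistance form]
Let $\F$ be a linear space of real functions on a set $X$ which contains the constants and separates points. A nonnegative quadratic form $\E$ on $\F$ is a \emph{resistance form} if it vanishes exactly on the constants, makes $\F$ modulo constants a Hilbert space, and has the following two properties.
\begin{itemize}
\item If $u\in\F$, then $\hat u=(u\vee0)\wedge1\in\F$ and $\E(\hat u,\hat u)\le\E(u,u)$.
\item $R(x,y):=\sup\{|u(x)-u(y)|^2\mid u\in\F,\ \E(u,u)\le1\}<\infty$ for all $x,y\in X$.
\end{itemize}
The function $R$ is a metric, called the \emph{resistance metric}.
\end{defi}

On a finite set, a resistance form is the energy of a connected electrical network and $R$ is the effective resistance. Every tree metric is a resistance metric. So are the effective resistances of the Sierpi\'nski gasket and carpet, which have cycles at all scales, and of many non-local forms.

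Sasaya \cite{Sas} related the geometry of $R$ to the heat kernel. Recall that the \emph{Ahlfors regular conformal dimension} $\ard(X,R)$ is the infimum of the dimensions of Ahlfors regular metrics quasisymmetric to $R$. For a complete space it is finite if and only if the space is doubling and uniformly perfect \cite[Theorem 3.5]{Sas}.

\begin{ass}\label{ass}
$(X,R)$ is complete, doubling and uniformly perfect, and has more than one point.
\end{ass}

Under this assumption the set $\mathcal M$ of doubling Borel measures on $(X,R)$ is nonempty. For $\mu\in\mathcal M$, the form $(\E,\F)$ induces a regular Dirichlet form on $L^2(X,\mu)$ with a continuous heat kernel $p_\mu$ \cite[Lemma 1.8]{Sas}.

\begin{thm}[{\cite[Theorem 1.9]{Sas}}]\label{sasaya}
Under Assumption \ref{ass}, for each $\mu\in\mathcal M$ the limit
\[\uds(\mu)=\lim_{t\to\infty}\ \sup_{x\in X,\ 0<s<\diam X}\frac{2\log\bigl(p_\mu(s/t,x,x)/p_\mu(s,x,x)\bigr)}{\log t}\]
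exists, and $\ard(X,R)\le\uds(\mu)<2$.
\end{thm}

We call $\uds(\mu)$ the \emph{uniform spectral dimension}. Theorem \ref{sasaya} is a one-sided bound for a quasisymmetric invariant of $R$. Our main theorem shows that the same exponent decides exactly which Euclidean spaces contain $R$ itself.

\begin{thm}\label{main}
Suppose that Assumption \ref{ass} holds, and let $N\ge3$. Then $(X,R)$ has a bi-Lipschitz embedding into $\RR^N$ if and only if
\[\uds(\mu)<\frac{2N}{N+1}\quad\text{for some }\mu\in\mathcal M.\]
\end{thm}

Since $\uds<2$, every resistance form satisfying Assumption \ref{ass} can thus be realized on a closed subset of a Euclidean space in such a way that $R(x,y)$ is comparable to $|x-y|$. With $d_*=\inf_{\mu\in\mathcal M}\uds(\mu)$, the least possible dimension $N\ge3$ is
\[3\vee\Bigl(\Bigl\lfloor\frac{d_*}{2-d_*}\Bigr\rfloor+1\Bigr).\]
For local forms, $d_*$ is the upper $2$-spectral dimension of \cite{Kig20}, by \cite[Theorem 1.10]{Sas}. We deduce Theorem \ref{main} from the next result, which does not need Assumption \ref{ass}.

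\begin{thm}\label{main2}
Let $R$ be the resistance metric of any resistance form on $X$, and let $N\ge3$. Then $(X,R)$ has a bi-Lipschitz embedding into $\RR^N$ if and only if $\ad(X,R)<N$. In particular, $(X,R)$ embeds into some Euclidean space if and only if it is doubling.
\end{thm}

For the standard form on the Sierpi\'nski gasket, $\ad(X,R)=\log3/\log(5/3)\in(2,3)$, so the least dimension is $3$. For the Sierpi\'nski carpet, $\ad(X,R)=\log8/\log\rho_{\mathrm{SC}}$, where $\rho_{\mathrm{SC}}$ is the resistance scaling factor of \cite{BB}. The numerical value $\rho_{\mathrm{SC}}\approx1.2515$ of \cite{BBS} corresponds to least dimension $10$.

The restriction $N\ge3$ is necessary. The metric graph $K_{3,3}$ has a resistance metric of Assouad dimension $1$, and it has no topological embedding into the plane. Nor can $\uds$ be replaced by the pointwise spectral dimension. The example in \cite[Section 5]{Sas} has pointwise spectral dimension less than $3/2$ and $\ard(X,R)>3/2$, so by Theorems \ref{sasaya} and \ref{main} it does not embed into $\RR^3$.

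Our last theorem gives the optimal order of the distortion when the dimension is not restricted.

\begin{thm}\label{dist}
There is a universal constant $C$ such that, for $\lambda\ge16$ and $1<p<\infty$, every $\lambda$-doubling resistance metric space embeds into $L^p$ with distortion at most
\[C(\log\log\lambda)^{\min\{1/2,\,1/p\}}.\]
For each $p$ this order is optimal. In particular, the effective resistance metric of any connected network with $n\ge16$ vertices embeds into a Euclidean space with distortion at most $C\sqrt{\log\log n}$.
\end{thm}

The isometric embedding of $\sqrt R$ into Hilbert space is classical, and Theorem \ref{dist} concerns $R$ itself. To our knowledge, the best earlier bound for $n$-point resistance metrics was $O(\sqrt{\log n})$, a case of the theorem of Chang, Naor and Ren \cite{CNR} on metrics of negative type. For trees with $n$ vertices, the upper bound in Theorem \ref{dist} with $\lambda=n$ is due to Matou\v sek \cite{Mat}, and the matching lower bound goes back to Bourgain \cite{Bou}. So arbitrary networks are no worse than trees in this respect.

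We briefly explain the method. Assouad's construction adds bump functions at all scales, and the exponent $\theta<1$ makes their slopes summable. For $\theta=1$ the slopes may accumulate. The proofs for trees avoid this by decomposing the tree into paths, which is not available here. Instead we measure a function $f$ on a small ball by the electrical current that it drives through the ball. This quantity is a seminorm and dominates the Lipschitz constant. Suppose that the total current is at most $1$, and that two small balls each carry more than $2/3$ of it. Then they are essentially connected in series, so $f$ already separates them (Corollary \ref{hot}). Hence new bumps are needed only where the current is below a fixed threshold, and the slopes stay bounded. To reach the exact dimension we combine this principle with a random perturbation, which uses $\ad(X,R)<N$, and a general position argument, which uses $N\ge3$ and Theorem \ref{sasaya}.

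The paper is organized as follows. Section \ref{seccur} develops the estimates for currents. Section \ref{seccov} derives a covering property from Theorem \ref{sasaya} and records two consequences. Theorems \ref{main} and \ref{main2} are proved in Section \ref{secpf}, and Theorem \ref{dist} in Section \ref{secdist}.

\subsection{Notation}
\begin{itemize}
\item Balls are closed: $B(x,r)=\{y\mid R(x,y)\le r\}$. We write $R(x,A)=\inf_{y\in A}R(x,y)$, with $R(x,\emptyset)=\infty$.
\item An \emph{$s$-net} of a set $Y$ is a maximal subset with mutual distances greater than $s$. Each point of $Y$ is within distance $s$ of it.
\item $\osc_Bf=\sup_Bf-\inf_Bf$, and $\Lip f$ is the Lipschitz constant of $f$ on $X$.
\item $|\cdot|$ is the maximum norm on $\RR^N$, and $F_1,\dots,F_N$ are the coordinates of a map $F$ into $\RR^N$.
\item For disjoint nonempty sets $A,A'$, the \emph{resistance between sets} $\Res(A,A')$ is the reciprocal of the least energy of a function equal to $1$ on $A$ and $0$ on $A'$. Note that $\Res(x,A)\le R(x,A)$.
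\end{itemize}

\section{Currents of resistance forms}\label{seccur}

We use the following facts from \cite[Chapter 2]{Kig01}. For a finite nonempty set $B\subset X$, the \emph{trace} $\E_B(f,f)=\min\{\E(u,u)\mid u|_B=f\}$ is a resistance form on $B$, and it has the same resistances between subsets of $B$ as $\E$. There are conductances $c^B_{xy}=c^B_{yx}\ge0$ such that
\[\E_B(f,u)=-\sum_{x\in B}u(x)L_Bf(x),\qquad L_Bf(x)=\sum_{y\in B}c^B_{xy}\bigl(f(y)-f(x)\bigr).\]
If $A\subset B$ and $h$ is the $\E_B$-harmonic extension of a function $u$ on $A$, then $\E_B(f,h)=\E_A(f,u)$ for every $f$.

In the rest of this section $X$ is finite.

\begin{defi}[Current]
The \emph{current} of a function $f$ through a nonempty set $B\subset X$ is
\[I(f,B)=\max\{\E_B(f,u)\mid 0\le u\le1\}=\sum_{x\in B}\bigl(L_Bf(x)\bigr)^+=\frac12\sum_{x\in B}|L_Bf(x)|.\]
\end{defi}

The three expressions agree because $\sum_xL_Bf(x)=0$. They depend only on $f|_B$, and
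\begin{equation}\label{dual}
|\E_B(f,u)|\le I(f,B)\osc_Bu .
\end{equation}

\begin{lem}\label{basic}
\begin{enumerate}
\item $I(\cdot,B)$ is a seminorm which vanishes on constants, and $I(f,A)\le I(f,B)$ if $A\subset B$. Moreover, $|f(x)-f(y)|\le I(f,B)R(x,y)$ for $x,y\in B$.
\item For $a,b\in X$, the function $v_{a,b}=\frac12\bigl(R(a,b)+R(b,\cdot)-R(a,\cdot)\bigr)$ satisfies $I(v_{a,b},X)\le1$.
\item Let $\Gamma:\RR^m\to\RR$ be concave and nondecreasing in each variable, and let $(p_j(x))_j$ be a supergradient of $\Gamma$ at $(f_j(x))_j$. Then
\[I\bigl(\Gamma(f_1,\dots,f_m),B\bigr)\le\sum_j\bigl(\max_Bp_j\bigr)I(f_j,B).\]
In particular, truncating a function at a constant level does not increase its current.
\item $I(fg,B)\le2\bigl(\max_B|f|\bigr)I(g,B)+2\bigl(\max_B|g|\bigr)I(f,B)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The first assertion is clear. Monotonicity holds because harmonic extension preserves the bounds $0\le u\le1$. Finally, $I(f,\{x,y\})=|f(x)-f(y)|/R(x,y)$ for $x\ne y$.

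(2) For $x\in X$, let $g_x$ satisfy $g_x(b)=0$ and $\E(g_x,u)=u(x)-u(b)$ for all $u$. Then $R(x,y)=\E(g_x-g_y,g_x-g_y)$, so $g_a(x)=\E(g_a,g_x)=v_{a,b}(x)$. Hence $\E(v_{a,b},u)=u(a)-u(b)$.

(3) Put $f=\Gamma(f_1,\dots,f_m)$. By concavity, $L_Bf(x)\le\sum_jp_j(x)L_Bf_j(x)$; this is a form of Kato's inequality. Since $p_j\ge0$, we may take positive parts and sum over $x$. For truncations, apply this to $\Gamma(z)=z\wedge c$ and the functions $\pm f$.

(4) We have
\[L_B(fg)(x)=f(x)L_Bg(x)+g(x)L_Bf(x)+\sum_yc^B_{xy}\bigl(f(y)-f(x)\bigr)\bigl(g(y)-g(x)\bigr).\]
By the Cauchy--Schwarz inequality and \eqref{dual}, the last term contributes at most
\[\bigl(\E_B(f,f)\E_B(g,g)\bigr)^{1/2}\le2\bigl(\max_B|f|\,I(g,B)\cdot\max_B|g|\,I(f,B)\bigr)^{1/2}\]
to $\frac12\sum_x|L_B(fg)(x)|$. Now use $2\sqrt{st}\le s+t$.
\end{proof}

\begin{lem}\label{harnack}
\begin{enumerate}
\item If $A$ and $A'$ have diameter at most $s$ and are at distance at least $t>2s$, then $\Res(A,A')\ge t-2s$.
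\item If $h\ge0$ is harmonic outside a nonempty set $A$ and $x\notin A$, then
\[h(y)\ge\bigl(1-R(x,y)/\Res(x,A)\bigr)h(x)\quad\text{for all }y\in X.\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take $a\in A$ and $b\in A'$. Truncate the $1$-Lipschitz function $v_{a,b}$ at the levels $s$ and $R(a,b)-s$. The result equals $s$ on $A'$ and $R(a,b)-s$ on $A$. By \eqref{dual} its energy is at most $R(a,b)-2s$. Thus $\Res(A,A')\ge R(a,b)-2s$.

(2) Let $e$ be the energy minimizer with $e(x)=1$ and $e|_A=0$. Then $I(e,X)=1/\Res(x,A)$, so $e(y)\ge1-R(x,y)/\Res(x,A)$. The maximum principle gives $h\ge h(x)e$.
\end{proof}

The next proposition is the basis of both constructions. It says that small sets which are far apart, but are at nearly the same potential, have to share the available current.

\begin{prop}\label{series}
Let $B_1,\dots,B_m$ have diameter at most $s>0$ and mutual distances at least $t\ge4s$, and let $B$ be their union. If $I(f,B)\le1$, then
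\[\sum_{j=1}^mI(f,B_j)\le1+4m^3\,\frac{s+\osc_Bf}{t}.\]
\end{prop}

\begin{proof}
We work in the network $\E_B$. Choose $u_j:B_j\to[0,1]$ with $\E_{B_j}(f,u_j)=I(f,B_j)$, and let $h_j$ be its harmonic extension to $B$. Fix points $x_l\in B_l$. Lemma \ref{harnack}, applied to $h_j$ and $1-h_j$, gives $|h_j-h_j(x_l)|\le2s/t$ on $B_l$ for $l\ne j$. Put
\[c_l=\sum_{j\ne l}h_j(x_l)\in[0,m],\qquad u=\sum_jh_j-\sum_lc_l1_{B_l}.\]
Then $|u-u_l|\le2ms/t$ on $B_l$, so $\osc_Bu\le1+4ms/t$.

The total conductance of the edges between $B_j$ and $B_l$ is at most $1/\Res(B_j,B_l)\le2/t$. Hence $I(1_{B_l},B)\le2m/t$. By \eqref{dual},
\[\sum_jI(f,B_j)=\E_B(f,u)+\sum_lc_l\,\E_B(1_{B_l},f)\le1+\frac{4ms}t+\frac{2m^3}{t}\osc_Bf.\qedhere\]
\end{proof}

From now on we fix $K=2000$.

\begin{cor}\label{hot}
\begin{enumerate}
\item Let $R(x,y)\ge Ks>0$ and $I(f,B(x,s)\cup B(y,s))\le1$. If $I(f,B(x,s))>2/3$ and $I(f,B(y,s))>2/3$, then
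\[|f(x)-f(y)|\ge4R(x,y)/K.\]
\item For $\theta\in(0,1)$ there is $C_\theta$, depending only on $\theta$, with the following property. If $I(f,B)\le1$, $\diam B\le t$ and $0<s\le t$, then
\[H=\{x\mid B(x,s)\subset B,\ I(f,B(x,s))>\theta\}\]
is a union of at most $C_\theta t/s$ sets of diameter at most $C_\theta s$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) The two balls have diameter at most $2s$ and are at distance at least $R(x,y)/2$. The oscillation of $f$ on their union is at most $|f(x)-f(y)|+2s$. Proposition \ref{series} gives
\[\tfrac13<64\bigl(4s+|f(x)-f(y)|\bigr)/R(x,y),\]
and the claim follows because $1/192>8/K$.

(2) The set $f(B)$ is covered by at most $2t/s$ intervals of length $s$. Let $J$ be one of them and $m=\lceil2/\theta\rceil$. Suppose that $H\cap f^{-1}(J)$ contains $m$ points with mutual distances greater than $(20m^3+2)s$. The oscillation of $f$ on the union of the balls of radius $s$ around these points is at most $3s$. Proposition \ref{series} then bounds the sum of their currents by $2$, while this sum exceeds $m\theta\ge2$. So $H\cap f^{-1}(J)$ is covered by fewer than $m$ balls of radius $(20m^3+2)s$.
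\end{proof}

A distance function can have a large current, as one sees at the center of a star. We therefore build cutoff functions from smoothed distance functions.

\begin{lem}\label{cutoff}
Let $X$ be $\lambda$-doubling with $\lambda\ge2$. For $E\subset X$ and $s>0$ there is $\chi:X\to[0,1]$ such that $\chi=1$ on $E$, $\chi(x)=0$ if $R(x,E)\ge s$, and
\[\Lip\chi\le\frac{48}s,\qquad I(\chi,B)\le\frac{96}s\,\lambda^{48\diam B/s}\quad\text{for all nonempty }B\subset X.\]
\end{lem}

We call $\chi$ the \emph{cutoff of $E$ at scale $s$}.

\begin{proof}
We may assume $E\ne\emptyset$. Let $\delta=s/8$, let $V$ be a $\delta$-net of $X$, and let $V'=\{a\in V\mid R(a,E)\le4\delta\}$. For $W=V,V'$ put
\[Z_W(x)=\sum_{a\in W}\lambda^{-3R(a,x)/\delta},\qquad S_W=-\log_\lambda Z_W.\]
We have $Z_V\ge\lambda^{-3}$. For each integer $j\ge1$, the ball $B(x,j\delta)$ is covered by $\lambda^j$ balls of radius $\delta/2$, so it contains at most $\lambda^j$ points of $V$. Hence the points $a$ with $R(a,x)\ge4\delta$ contribute at most $\sum_{j\ge4}\lambda^{1-2j}\le\lambda^{-6}$ to $Z_V(x)$. It follows that $Z_{V'}/Z_V\ge1-\lambda^{-3}$ on $E$, and that $Z_{V'}(x)/Z_V(x)\le\lambda^{-3}$ if $R(x,E)\ge s$. Therefore
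\[\chi=\bigl((2-S_{V'}+S_V)\vee0\bigr)\wedge1\]
has the required values. Each $S_W$ is $3/\delta$-Lipschitz, which gives the bound on $\Lip\chi$.

Fix $o\in X$ and put $f_a=3(R(a,\cdot)-R(o,\cdot))/\delta$, so that $I(f_a,B)\le6/\delta$. Then
\[S_W-3R(o,\cdot)/\delta=\Gamma\bigl((f_a)_{a\in W}\bigr),\quad\text{where }\Gamma(z)=-\log_\lambda\sum_a\lambda^{-z_a}.\]
The function $\Gamma$ is concave. Its gradient $p_a(x)=\lambda^{-3R(a,x)/\delta}/Z_W(x)$ satisfies $\sum_ap_a(x)=1$ and $p_a(y)\le\lambda^{6R(x,y)/\delta}p_a(x)$. By Lemma \ref{basic} (3), the current of $S_W-3R(o,\cdot)/\delta$ through $B$ is at most $(6/\delta)\lambda^{6\diam B/\delta}$. Subtract the cases $W=V$ and $W=V'$, and truncate.
\end{proof}

\section{Coverings by two families}\label{seccov}

In this section we use Theorem \ref{sasaya} to show that doubling resistance metrics are one-dimensional at every scale. In the first two lemmas $X$ may be infinite.

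\begin{lem}\label{nagata}
If $(X,R)$ is doubling, then the following holds for some $C_0\ge1$.
\begin{itemize}
\item[\textup{(G2)}] For every $s>0$ there are two families of sets of diameter at most $C_0s$ which together cover $X$, and such that distinct members of the same family are at distance greater than $s$.
\end{itemize}
\end{lem}

\begin{proof}
Property (G2) says that the Nagata dimension is at most $1$ \cite[Proposition 2.5]{LS}. The Nagata dimension is an integer, is invariant under quasisymmetric maps \cite[Theorem 1.2]{LS}, and is at most the Assouad dimension \cite[Theorem 1.1]{LR}. Under Assumption \ref{ass}, Theorem \ref{sasaya} provides a metric quasisymmetric to $R$ which is Ahlfors regular of dimension less than $2$. So (G2) holds in this case.

Since (G2) passes to subsets, it remains to embed $(X,R)$ isometrically into a space satisfying Assumption \ref{ass}. We attach tails to nets, in the spirit of \cite{GT}. For $k\in\mathbb Z$ and each $x$ in a fixed $2^k$-net of $X$, adjoin a copy $J_{x,k}$ of the interval $[2^k,2^{k+1}]$. For $y\in J_{x,k}$, let $\pi(y)=x$ and let $\ell(y)$ be the coordinate of $y$. For $y\in X$, let $\pi(y)=y$ and $\ell(y)=0$. On the resulting set $\tilde X$ put
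\[\tilde R(y,y')=\begin{cases}|\ell(y)-\ell(y')|&\text{if $y,y'$ lie in the same interval,}\\ \ell(y)+R(\pi(y),\pi(y'))+\ell(y')&\text{otherwise.}\end{cases}\]
On every finite set, $\tilde R$ is the effective resistance of a finite network with pendant paths attached. As $\tilde X$ is separable, its completion carries a resistance form with metric $\tilde R$, by \cite[Theorem 2.1.12]{Kig01} and \cite[Theorem 3.13]{Kig12}.

Consider a ball of radius $2r$ around $y$. Apart from a part of the interval containing $y$, it consists of points $y'$ with $\ell(y')\le2r$ and $\pi(y')\in B(\pi(y),2r)$. Those with $\ell(y')\le r/8$ are within $r/8$ of the ball $B(\pi(y),2r)$ of $X$. The others lie in boundedly many intervals of length at most $2r$. Thus $\tilde X$ is doubling.

If $r\le\ell(y)/4$, the interval containing $y$ has a point at distance $r$ from $y$. Otherwise choose an interval $J_{x,k}$ not containing $y$, with $r\le2^k<4r$ and $R(x,\pi(y))\le2^k$. Its lower endpoint is at distance between $r$ and $12r$ from $y$. Thus $\tilde X$ is uniformly perfect. Both properties pass to the completion.
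\end{proof}

\begin{lem}\label{nec}
If $N\ge2$ and $(X,R)$ has a bi-Lipschitz embedding into $\RR^N$, then $\ad(X,R)<N$.
\end{lem}

\begin{proof}
The space is doubling, so its image $Y\subset\RR^N$ satisfies (G2). Suppose that $\ad Y=N$. Then $Y$ is not porous \cite[Theorem 5.2]{Luu}. So for each $\delta>0$ there is a cube, of some side length $r$, all of whose points are within $\delta r$ of $Y$. Apply (G2) with $s=4\delta r$, and take the open $2\delta r$-neighborhoods of the members of the two families. After rescaling, we obtain an open cover of the unit cube with multiplicity at most $2$ and mesh $O(\delta)$. This is impossible for small $\delta$, because the cube has covering dimension $N\ge2$.
\end{proof}

The next lemma replaces functions, in a region where their currents are small, by functions which locally depend on one common parameter.

\begin{lem}\label{flat}
Let $X$ be finite and satisfy \textup{(G1)} and \textup{(G2)}, and put $\Lambda=4C_0+4$. For $Z\subset X$ and $s>0$ there are a linear operator $P=P_{Z,s}$ on the functions on $X$ and a function $\chi:X\to[0,1]$ such that the following hold for every $x\in X$.
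\begin{enumerate}
\item $P1=1$, and $Pg(x)$ depends only on the restriction of $g$ to $B(x,\Lambda s)$.
\item If $R(x,Z)\ge2s$, then $Pg=g$ on $B(x,s)$ for all $g$.
\item There are $p,p'\in B(x,\Lambda s)$ such that $Pg=g(p)\chi+g(p')(1-\chi)$ on $B(x,s)\cap Z$ for all $g$.
\item If $I(g,B(z,\Lambda s))\le\theta$ for every $z\in Z$, then
\[|Pg-g|\le C\theta s,\qquad I(Pg-g,B(x,s))\le C\theta,\qquad\Lip(Pg-g)\le C\theta,\]
where $C$ depends only on $C_0$ and $\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
Take families $\mathcal U,\mathcal U'$ as in (G2) at scale $4s$, and choose a base point in each member. Let $\chi$ and $\psi$ be the cutoffs at scale $s$ of $\bigcup\mathcal U$ and $Z$, respectively. If $\chi(y)>0$, let $p(y)$ be the base point of the unique member of $\mathcal U$ at distance less than $s$ from $y$. If $\chi(y)<1$, let $p'(y)$ be the base point of the unique member of $\mathcal U'$ containing $y$. Omitting terms with coefficient zero, define
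\[Qg(y)=\chi(y)g(p(y))+(1-\chi(y))g(p'(y)),\qquad Pg=g+\psi\,(Qg-g).\]
On $B=B(x,s)$, the maps $p$ and $p'$ are constant where they are defined, by the separation of the families. Their values lie in $B(x,(4C_0+2)s)$. If one of them is nowhere defined on $B$, we take $x$ as its value. This proves (1), (2) and (3).

For the first two bounds in (4) we may assume that $R(x,z)<2s$ for some $z\in Z$. Then $B\cup\{p,p'\}\subset B(z,\Lambda s)$, and $g$ is $\theta$-Lipschitz on this ball. So $|Qg-g|\le C\theta s$ on $B$, and
\[I(Qg-g,B)\le|g(p)-g(p')|\,I(\chi,B)+\theta\le C\theta.\]
Since $I(\psi,B)\le C/s$, Lemma \ref{basic} (4) gives $I(Pg-g,B)\le C\theta$. The Lipschitz bound follows from the second bound for pairs at distance at most $s$, and from the first bound for all other pairs.
\end{proof}

\section{Proof of main results}\label{secpf}

Until the end of the proof of Proposition \ref{step}, $X$ is finite and satisfies (G1) and (G2), where $\beta<N$ and $N\ge3$. The letter $C$ denotes constants that depend only on $C_0$, $\beta$ and $N$. Put
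\[a=(2N+2)(2N+1)^2+1,\qquad b=\Bigl\lceil\frac{aN}{N-\beta}\Bigr\rceil>a.\]
The number $\eps>0$ will be small in terms of $C_0$, $\beta$ and $N$, and the constants $C$ do not depend on it.

We use the Lov\'asz local lemma in the following form \cite[Chapter 5]{AS}. Consider finitely many events, each determined by some of a family of independent random variables. Suppose that each has probability at most $p$ and shares variables with at most $d$ others. If $ep(d+1)\le1$, then with positive probability none of them occurs.

\begin{defi}[Admissible map]
Let $\rho>0$ and $\sigma=\eps^a\rho$. A map $F:X\to\RR^N$ is \emph{admissible at scale $\rho$} if the following hold for all $x,y\in X$ and $1\le i\le N$.
\begin{itemize}
\item[(A1)] $I(F_i,B(x,\sigma))\le1$.
\item[(A2)] If $0<s\le\sigma$ and $Ks\le R(x,y)\le10\rho$, and both $I(F_i,B(x,s))$ and $I(F_i,B(y,s))$ exceed $3/4$, then $|F_i(x)-F_i(y)|\ge3R(x,y)/K$.
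\end{itemize}
\end{defi}

\begin{prop}\label{step}
The following holds if $\eps$ is small enough. Let $F$ be admissible at scale $\rho$, and put $\sigma=\eps^a\rho$, $\rho'=\eps^b\rho$ and $\sigma'=\eps^a\rho'$. Then there is a map $F'$, admissible at scale $\rho'$, such that
\begin{gather}
|F'-F|\le\sigma/10,\qquad\Lip(F'-F)\le1/K,\label{close}\\
|F'(z)-F'(w)|\ge\sigma'\quad\text{whenever }\rho'\le R(z,w)\le\rho.\label{sep}
\end{gather}
\end{prop}

\begin{rem}
Sums of bump functions over nets come from \cite{Ass}. The local lemma was used for embeddings of doubling spaces in \cite{GKL,NN}, and corrections chosen scale by scale appear in \cite{DS}. The moment bound in Step 2 is modeled on the estimates for local times of Gaussian fields \cite{Pit}. Steps 3 and 4 are a quantitative version of the fact that two graphs in $\RR^3$ are disjoint after a generic translation.
\end{rem}

\begin{proof}
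\emph{Step 1: random bumps which avoid large currents.} Put $t=\rho'/(10K)$ and
\[H_i=\{x\mid I(F_i,B(x,t))>3/4\},\qquad\mathcal S=\{2^jt\mid j\ge0,\ 2^jt\le\sigma/7\}.\]
For small $\eps$ we have $t\in\mathcal S$ and $\#\mathcal S\le C\log(1/\eps)$. For $s\in\mathcal S$, let $V_s$ be an $s$-net of $X$. For $v\in V_s$, let $\varphi_{v,s}$ be the cutoff of $B(v,2s)$ at scale $s$. Call $v\in V_s$ \emph{$(s,i)$-active} if $R(v,H_i)>5s$. Define a random map $\Psi^s:X\to\RR^N$ by
\[\Psi^s_i=s\sum_{v\ (s,i)\text{-active}}\xi_{v,s,i}\,\varphi_{v,s},\]
where the $\xi_{v,s,i}$ are independent and uniform on $[-1,1]$. By (G1) and Lemma \ref{cutoff}, for every outcome,
\begin{equation}\label{psi}
|\Psi^s_i|\le Cs,\qquad\Lip\Psi^s_i\le C,\qquad I(\Psi^s_i,B(x,5s))\le C\quad(x\in X),
\end{equation}
and $\Psi^s_i$ vanishes at all points within $2s$ of $H_i$. Let
\[W=\eps\sum_{s\in\mathcal S}\Psi^s,\qquad\Phi=F+W.\]
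Since $\eps\log(1/\eps)\to0$ as $\eps\to0$, we may assume that, for every outcome,
\begin{equation}\label{W}
|W|\le C\eps\sigma,\qquad\Lip W\le\frac1{4K},\qquad I(W_i,B(x,5t))\le\frac1{4K}\quad(x\in X).
\end{equation}

We use (A2) only through the following consequence.
\begin{itemize}
\item[$(*)$] Let $s\in\mathcal S$ and $7Ks\le R(x,y)\le10\rho$. If $|\Phi_i(x)-\Phi_i(y)|\le10t$ for some outcome, then $R(x,H_i)>6s$ or $R(y,H_i)>6s$.
\end{itemize}
Indeed, otherwise $F_i$ has current greater than $3/4$ through both $B(x,7s)$ and $B(y,7s)$. Then (A2) and \eqref{W} give $|\Phi_i(x)-\Phi_i(y)|\ge2R(x,y)/K\ge14t$.

\medskip
\emph{Step 2: bounding the multiplicity.} Write $V=V_t$. Call $x,y\in V$ \emph{linked} if
\[7Kt\le R(x,y)\le2\rho\quad\text{and}\quad|\Phi(x)-\Phi(y)|\le5t.\]

\begin{cla}
With positive probability, every point of $V$ is linked to at most $\eps^{-N-1}$ points.
\end{cla}

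Call a nonempty set $A\subset V$ \emph{spread} if its mutual distances lie in $[7Kt,4\rho]$. Put
\[q(x,y)=\frac{140K\,t}{\eps\,(R(x,y)\wedge\sigma)}.\]
We first show that for each spread set $A$ and each $i$, there is a tree $\tau$ with vertex set $A$ such that
\begin{equation}\label{tree}
\PP(\osc_A\Phi_i\le10t)\le\prod_{xy\in\tau}q(x,y).
\end{equation}
We use induction on $\#A$. The case $\#A=1$ is trivial, and we may assume that the probability is positive. Let $x,y$ be a closest pair in $A$, and let $s$ be the largest element of $\mathcal S$ with $7Ks\le R(x,y)$. Then $s\ge(R(x,y)\wedge\sigma)/(14K)$. By $(*)$ we may assume that $R(x,H_i)>6s$. A point $v\in V_s$ within $s$ of $x$ is $(s,i)$-active. Moreover, $\varphi_{v,s}$ equals $1$ at $x$ and vanishes on $A\setminus\{x\}$. Condition on all variables except $\xi_{v,s,i}$. This determines $\Phi_i$ on $A\setminus\{x\}$, and leaves $\Phi_i(x)$ uniform on an interval of length $2\eps s$. Hence
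\[\PP(\osc_A\Phi_i\le10t)\le\frac{10t}{\eps s}\,\PP(\osc_{A\setminus\{x\}}\Phi_i\le10t).\]
Adding the edge $xy$ to a tree for $A\setminus\{x\}$ proves \eqref{tree}.

The coordinates of $\Phi$ are independent. Bounding each of the $N$ probabilities by the largest one, we obtain
\begin{equation}\label{trees}
\PP(\osc_A\Phi_i\le10t\text{ for all }i)\le\sum_{\tau}\prod_{xy\in\tau}q(x,y)^N,
\end{equation}
where the sum is over all trees on $A$. By (G1), $\beta<N$ and the choice of $b$, for each $x\in V$,
\begin{equation}\label{qsum}
\sum_{\substack{y\in V\\0<R(x,y)\le4\rho}}q(x,y)^N\le C\eps^{-N}\Bigl(\sum_{j\ge0}2^{j(\beta-N)}+\Bigl(\frac\rho t\Bigr)^\beta\Bigl(\frac t\sigma\Bigr)^N\Bigr)\le C\eps^{-N}.
\end{equation}

Fix $x_0\in V$ and put $k=bN$. Let $M$ be the number of tuples $(x_1,\dots,x_k)$ for which $A=\{x_0,\dots,x_k\}$ is a spread set of $k+1$ points with $\osc_A\Phi_i\le10t$ for all $i$. Sum \eqref{trees} over the tuples. For each tree on $\{0,\dots,k\}$, apply \eqref{qsum} $k$ times, removing each time a leaf other than $0$. This shows that $M$ has expectation at most $C\eps^{-Nk}$.

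If $x_0$ is linked to more than $\eps^{-N-1}$ points, then we can choose $x_1,\dots,x_k$ successively among these points, and each choice excludes at most $C$ of them. In this case $M\ge(\eps^{-N-1}/2)^k$. By Markov's inequality, this event has probability at most $C\eps^{bN}$. It is determined by the variables $\xi_{v,s,i}$ with $R(v,x_0)\le3\rho$. So it shares variables with at most $C(\rho/t)^\beta\le C\eps^{-b\beta}$ events of the same kind. The local lemma proves the claim.

We fix an outcome as in the claim. From now on $W$, $\Phi$ and the linked pairs are deterministic.

\medskip
\emph{Step 3: definition of $F'$.} Put $s_j=\eps^{(2N+2)(2N+1)^{j-1}}t$ for $j=1,2,3$. For small $\eps$ we have $2\Lambda s_1\le t$, $2\Lambda s_2\le s_1$ and $\sigma'\le s_3$. Let $\G$ be the family consisting of $\Phi_1,\dots,\Phi_N$ and the functions $t\varphi_{v,t}$ with $v\in V$. On each ball $B(x,5t)$, at most $C$ members of $\G$ are not identically zero, and each has current at most $C$.

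Let $\theta\in(0,1)$ be a constant to be chosen. Using Lemma \ref{flat}, define
\begin{align*}
Z_1&=\{x\mid I(g,B(x,\Lambda s_1))\le\theta\text{ for all }g\in\G\},&P_1&=P_{Z_1,s_1},\\
Z_2&=\{x\mid I(P_1g,B(x,\Lambda s_2))\le C_1\theta\text{ for all }g\in\G\},&P_2&=P_{Z_2,s_2}.
\end{align*}
Here $C_1$ exceeds the constant of Lemma \ref{flat} (4) by $1$, so that
\begin{equation}\label{nested}
Z_1\subset Z_2.
\end{equation}
Let $T=P_2P_1$. Then $T1=1$, and $Tg(x)$ depends only on the restriction of $g$ to $B(x,t)$. For $g\in\G$ and $x\in X$, Lemma \ref{flat} (4) gives
\begin{equation}\label{T}
|Tg-g|\le C\theta s_1,\qquad I(Tg-g,B(x,s_2))\le C\theta,\qquad\Lip(Tg-g)\le C\theta.
\end{equation}

Let $U$ be a new copy of the random map $\eps\Psi^t$, with variables $\xi_{v,i}$. Define
\[F'_i=T(\Phi_i+U_i),\quad\text{so that}\quad F'_i-F_i=W_i+U_i+(T-\mathrm{id})(\Phi_i+U_i).\]
The last term is a linear combination of the functions $Tg-g$ with $g\in\G$. The coefficients lie in $[-1,1]$, and at most $C$ of the functions are nonzero on any ball of radius $t$. So this term also satisfies the bounds \eqref{T}. None of the constants so far depends on $\theta$. We fix $\theta$ so small that the last two bounds for this term are at most $1/(2K)$, and that $C_1\theta<3/4$. Together with \eqref{psi} and \eqref{W}, this gives, for small $\eps$ and every outcome of $U$, both \eqref{close} and
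\begin{equation}\label{smallcur}
I(F_i'-F_i,B(x,\sigma'))\le1/K\quad(x\in X).
\end{equation}

We check that $F'$ is admissible at scale $\rho'$. If $I(F_i,B(x,\sigma'))\le3/4$, then \eqref{smallcur} gives $I(F'_i,B(x,\sigma'))\le1$. Otherwise $x\in H_i$, so $W_i=U_i=0$ on $B(x,2t)$. In particular $I(\Phi_i,B(x,s_2))>3/4$. This implies $R(x,Z_1)\ge2s_1$, so $P_1$ does not change any function on $B(x,s_1)$. Hence $I(P_1\Phi_i,B(x,s_2))>3/4$, and in the same way $P_2$ does not change any function on $B(x,s_2)$. Thus $F_i'=F_i$ on $B(x,\sigma')$, and (A1) for $F'$ follows from (A1) for $F$.

Next let $s\le\sigma'$ and $Ks\le R(x,y)\le10\rho'$, and suppose that $F'_i$ has current greater than $3/4$ through $B(x,s)$ and $B(y,s)$. By \eqref{smallcur}, $F_i$ has current greater than $2/3$ through both balls. For small $\eps$ both lie in $B(x,\sigma)$. Corollary \ref{hot} (1) gives $|F_i(x)-F_i(y)|\ge4R(x,y)/K$, and (A2) for $F'$ follows from \eqref{close}.

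\medskip
\emph{Step 4: general position.} It remains to choose $U$ so that \eqref{sep} holds. By scaling we may assume $t=1$. Then
\[s_1=\eps^{2N+2},\qquad s_2=s_1^{2N+1},\qquad s_3=s_2^{2N+1}.\]
Let $x\in V$ and $A=B(x,1)$. Call $Y\subset A$ \emph{$\delta$-small} if $\osc_YTg\le C_2\delta$ for all $g\in\G$, where $C_2$ is a sufficiently large constant. On such a set every $F_i'$ has oscillation at most $C\delta$, for every outcome of $U$.

\begin{cla}
\begin{enumerate}
\item $A\setminus Z_1$ is a union of at most $C/s_1$ sets which are $s_1$-small.
\item $(A\cap Z_1)\cup(A\setminus Z_2)$ is a union of at most $Cs_1^{-N}/s_2$ sets which are $s_2$-small.
\item $A\cap Z_2$ is a union of at most $Cs_2^{-N}/s_3$ sets which are $s_3$-small.
\end{enumerate}
\end{cla}

By \eqref{T}, each $Tg$ is $C$-Lipschitz on $A$. For (1), apply Corollary \ref{hot} (2) on $B(x,5)$, with radius $\Lambda s_1$, to $g/C$ for each of the boundedly many $g\in\G$ which are nonzero there.

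For $A\setminus Z_2$, cover $A$ by $Cs_1^{-N}$ balls $B(y,s_1/2)$ with $y\in A$. At most $C$ of the functions $P_1g$ are nonzero on $B(y,s_1)$, and each has current at most $C$ through this ball. By Corollary \ref{hot} (2), $B(y,s_1/2)\setminus Z_2$ is a union of at most $C/s_2$ sets of diameter at most $Cs_2$.

For $A\cap Z_1$, use the same balls. On $B(y,s_1)\cap Z_1$ we have $P_1g=g(p')+(g(p)-g(p'))\chi$ by Lemma \ref{flat} (3), where $|g(p)-g(p')|\le C$ and $\chi$ does not depend on $g$. Divide this set into at most $2/s_2$ parts, on each of which $\chi$ has oscillation at most $s_2$. Since $|Tg-P_1g|\le Cs_2$, their intersections with $A$ are $s_2$-small. This proves (2). The same argument with $P_2$ and balls of radius $s_2$ proves (3).

Now let $x,y$ be linked, $A=B(x,1)$ and $A'=B(y,1)$. Consider the event
\[\Omega_{xy}=\{|F'(z)-F'(w)|\le s_3\text{ for some }(z,w)\in A\times A'\}.\]
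For each $i$, one of $x,y$ is $(t,i)$-active by $(*)$; say it is $x$. The function $T\varphi_{x,t}$ equals $1$ on $A$ and $0$ on $A'$. So for $(z,w)\in A\times A'$, the difference $F'_i(z)-F'_i(w)$ is the sum of $\eps\xi_{x,i}$ and a term independent of $\xi_{x,i}$. As the coordinates are independent,
\[\PP\bigl(|F'(z)-F'(w)|\le\delta\bigr)\le(\delta/\eps)^N\quad\text{for all }\delta>0.\]
Consequently, if $Y\subset A$ and $Y'\subset A'$ are $\delta$-small and $\delta\ge s_3$, then the probability that a pair in $Y\times Y'$ witnesses $\Omega_{xy}$ is at most $C(\delta/\eps)^N$.

For every pair $(z,w)\in A\times A'$, both points lie outside $Z_1$, or both lie in $Z_1\cup(X\setminus Z_2)$, or both lie in $Z_2$. Indeed, if one of them lies in $Z_1$, then by \eqref{nested} the second or the third case occurs. The claim and $N\ge3$ now give
\[\PP(\Omega_{xy})\le C\eps^{-N}\bigl(s_1^{N-2}+s_1^{-2N}s_2^{N-2}+s_2^{-2N}s_3^{N-2}\bigr)\le C\eps^{-N}s_1=C\eps^{N+2}.\]
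The event $\Omega_{xy}$ is determined by the variables $\xi_{v,i}$ with $v\in B(x,5)\cup B(y,5)$. By Step 2 it shares variables with at most $C\eps^{-N-1}$ other such events. By the local lemma, we can choose $U$ so that no $\Omega_{xy}$ occurs.

Finally, let $\rho'\le R(z,w)\le\rho$. Choose $x,y\in V$ within distance $1$ of $z,w$, respectively. Then $7K\le R(x,y)\le2\rho$. If $x,y$ are linked, then $|F'(z)-F'(w)|>s_3\ge\sigma'$. If they are not, then $|\Phi(x)-\Phi(y)|>5$. By (A1) and \eqref{W}, $\Phi$ is $2$-Lipschitz on balls of radius $1$, so $|\Phi(z)-\Phi(w)|>1$. Since $|F'-\Phi|\le C\eps\le1/4$, we get $|F'(z)-F'(w)|\ge1/2\ge\sigma'$. This proves \eqref{sep}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Necessity is Lemma \ref{nec}. Suppose that $\ad(X,R)<\beta<N$. By Lemma \ref{nagata}, $X$ satisfies (G1) and (G2) for some $C_0$. Every finite subset of $X$, with the trace form, satisfies them with the same constants. It suffices to embed these subsets with bounded distortion. Indeed, $X$ is separable, so a diagonal argument then embeds a countable dense subset, and the embedding extends by continuity.

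So let $X$ be finite with at least two points. Put $\rho_k=\eps^{bk}\diam X$ and $\sigma_k=\eps^a\rho_k$. The map $F^0=0$ is admissible at scale $\rho_0$. Proposition \ref{step} gives successively maps $F^k$ which are admissible at scale $\rho_k$. By \eqref{close} they converge to a map $F$, and $|F-F^k|\le\sigma_k/5$.

Let $\rho_{k+1}<R(z,w)\le\rho_k$. By \eqref{sep},
\[|F(z)-F(w)|\ge\sigma_{k+1}-\tfrac25\sigma_{k+1}\ge\tfrac12\eps^{a+b}R(z,w).\]
For the upper bound, put $F^{-1}=0$. If $k\ge1$, then $R(z,w)\le\sigma_{k-1}$. So in all cases $|F^{k-1}(z)-F^{k-1}(w)|\le R(z,w)$, by (A1). Using \eqref{close} twice,
\[|F(z)-F(w)|\le(1+2/K)R(z,w)+\tfrac25\sigma_{k+1}\le2R(z,w).\]
Thus the distortion of $F$ is at most $4\eps^{-a-b}$, which depends only on $C_0$, $\beta$ and $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $\mu\in\mathcal M$ let
\[\alpha_\mu=\limsup_{s\to\infty}\ \sup_{x\in X,\ 0<r<\diam X}\frac{\log\bigl(\mu(B(x,r))/\mu(B(x,r/s))\bigr)}{\log s}.\]
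It is shown at the start of the proof of \cite[Theorem 1.10]{Sas} that $\uds(\mu)=2\alpha_\mu/(1+\alpha_\mu)$. So $\uds(\mu)<2N/(N+1)$ if and only if $\alpha_\mu<N$.

If $\beta>\alpha_\mu$, then there is $C$ such that
\begin{equation}\label{homog}
\mu(B(x,t))\le C(t/s)^\beta\mu(B(x,s))\quad\text{for all }x\in X,\ 0<s\le t,
\end{equation}
and a comparison of volumes gives (G1). Conversely, for every $\beta>\ad(X,R)$ the complete space $X$ carries a measure $\mu\in\mathcal M$ satisfying \eqref{homog}, by the theorem of Vol'berg--Konyagin and Luukkainen--Saksman \cite[Theorem 13.5]{Hei}. Hence $\inf_{\mu\in\mathcal M}\alpha_\mu=\ad(X,R)$, and Theorem \ref{main2} completes the proof.
\end{proof}

\section{Embeddings with optimal distortion}\label{secdist}

In this section we prove Theorem \ref{dist}, using only Section \ref{seccur}. We first construct, at a single scale, a random zero set in the sense of \cite{Rao,ALN} whose constants do not depend on the space. In Lemma \ref{moment} and Proposition \ref{zero}, $X$ is finite. Fix $o\in X$ and put $h=R(o,\cdot)$. For a nonempty set $S\subset X$ and $a\in S$, let $u^S_a$ be the harmonic extension to $X$ of the function $1_{\{a\}}$ on $S$. Thus $u_a^S\ge0$ and $\sum_{a\in S}u^S_a=1$.

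\begin{lem}\label{moment}
If $x\notin S$ and $h(a)\le h(x)+\delta$ for all $a\in S$, then
\[\sum_{a\in S}u^S_a(x)R(x,a)\le2\Res(x,S)+\delta.\]
\end{lem}

\begin{proof}
Let $v=v_{o,x}$. Then $v(x)=0$, and $v(a)\ge(R(x,a)-\delta)/2$ for $a\in S$. Let $\bar v=\sum_av(a)u_a^S$, and let $e$ be the energy minimizer with $e(x)=1$ and $e|_S=0$. We have $\E(e,\bar v)=0$. Since $\bar v-v$ vanishes on $S$ and $e$ is harmonic outside $S\cup\{x\}$,
\[\frac{\bar v(x)}{\Res(x,S)}=\E(e,\bar v-v)=-\E(e,v)\le I(v,X)\le1.\]
The lower bound for $v$ on $S$ now gives the claim.
\end{proof}

\begin{prop}\label{zero}
For every $r>0$ there is a random set $Z\subset X$ such that
\[\PP\bigl(w\in Z\text{ and }R(z,Z)\ge10^{-4}r\bigr)\ge1/12\quad\text{whenever }R(z,w)\ge r.\]
\end{prop}

\begin{proof}
Let $\delta=r/250$, and let $\eta$ be uniform on $[0,\delta)$. Divide $X$ into the \emph{bands} $h^{-1}([\eta+j\delta,\eta+(j+1)\delta))$, $j\in\mathbb Z$. In each nonempty band $Y$ choose a $6\delta$-net $S$. We give each $x\in Y$ a label in $S$ by one of two rules, selected by a single fair coin.
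\begin{itemize}
\item[(i)] The label is a point of $S$ nearest to $x$.
\item[(ii)] The label is the point $a\in S$ which minimizes $e_a/u_a^S(x)$, where the $e_a$ are independent exponential variables of mean $1$.
\end{itemize}
Rule (ii) is the rounding by exponential clocks of \cite{BNS}; see also \cite{KT}. It gives $x$ the label $a$ with probability $u^S_a(x)$. Select each label independently with probability $1/2$, and let $Z$ be the set of points whose label is selected.

Let $R(z,w)\ge r$ and $B=B(z,\delta/40)=B(z,10^{-4}r)$. Since $h$ is $1$-Lipschitz, $B$ lies in a single band with probability at least $19/20$. Fix such an $\eta$, let $Y$ be this band and $S$ its net, and write $u_a=u_a^S$. Call a labeling \emph{good} if all points of $B$ have the same label and $w$ has a different one. We show that one of the two rules is good with probability at least $3/4$.

If $R(z,a)\le2\delta$ for some $a\in S$, then rule (i) gives the label $a$ to all of $B$. It does not give this label to $w$, because $R(w,a)>6\delta$. So rule (i) is good.

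Suppose that $R(z,S)>2\delta$. For $y\in B$, Lemma \ref{moment} gives
\[\Res(y,S)\ge\bigl(R(y,S)-\delta\bigr)/2\ge39\delta/80.\]
By Lemma \ref{harnack} (2), $\gamma u_a(z)\le u_a(y)\le\gamma^{-1}u_a(z)$ for all $a\in S$, where $\gamma=18/19$. Hence rule (ii) gives the label $a$ to all of $B$ whenever
\[\frac{e_a}{\gamma u_a(z)}<\frac{\gamma e_{a'}}{u_{a'}(z)}\quad\text{for all }a'\ne a.\]
This event has probability at least $\gamma^2u_a(z)$. So $B$ has a single label with probability at least $\gamma^2$.

If $w\notin Y$, its label differs from that of $z$. For each point of $Y$, the expected distance to its label is at most $13\delta$, by Lemma \ref{moment}. So if $w\in Y$, then $z$ and $w$ have the same label with probability at most $26\delta/r=26/250$. Thus rule (ii) is good with probability at least $\gamma^2-26/250>3/4$.

Given a good labeling, we have $w\in Z$ and $B\cap Z=\emptyset$ with probability $1/4$. Since $\frac{19}{20}\cdot\frac12\cdot\frac34\cdot\frac14>\frac1{12}$, the proof is complete.
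\end{proof}

\begin{proof}[Proof of Theorem \ref{dist}]
Hilbert space embeds isometrically into $L^p$, so it suffices to prove the bound $C(\log\log\lambda)^{1/p}$ for $p\ge2$. By the usual ultraproduct argument (see \cite{Ost}), it suffices to treat finite subsets. These are $\lambda^2$-doubling. After renaming $\lambda$, we may therefore assume that $X$ is finite and $\lambda$-doubling, with at least two points.

Let $L$ be the least integer with $2^L\ge3\cdot10^6\log_2\lambda$. Fix $j\in\{1,\dots,L\}$, and put
\[r_k=2^{j-kL}\diam X,\qquad s_k=10^{-4}r_k\qquad(k\ge0).\]
Then $6r_{k+1}\le s_k$ and $\lambda^{288r_{k+1}/s_k}\le2$. Let $Z_k$ be the random set of Proposition \ref{zero} at scale $r_k$, and let $\omega_k$ be a uniform random sign, all independent. Starting from $f_0=0$, define
\[H_k=\{x\mid I(f_k,B(x,s_k))>2/3\},\qquad f_{k+1}=f_k+\omega_k\frac{s_k}{600}(1-\chi_k),\]
where $\chi_k$ is the cutoff of $Z_k\cup H_k$ at scale $s_k$. Let $f^{(j)}=\lim_kf_k$.

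We claim that, for every outcome,
\begin{equation}\label{inv}
I(f_k,B(x,3r_k))\le1\quad\text{for all }x\in X,\ k\ge0.
\end{equation}
Assume this for $k$, and let $B=B(x,3r_{k+1})$. If $I(f_k,B)>2/3$, then $B\subset H_k$, and so $f_{k+1}=f_k$ on $B$. Otherwise Lemma \ref{cutoff} gives $I(f_{k+1},B)\le2/3+192/600<1$. This proves \eqref{inv}.

If $r_{k+1}<R(x,y)\le r_k$, then \eqref{inv} and Lemma \ref{cutoff} give
\[|f^{(j)}(x)-f^{(j)}(y)|\le R(x,y)+\frac{48}{600}R(x,y)+\sum_{l>k}\frac{s_l}{600}\le2R(x,y).\]
Hence $f^{(j)}$ is always $2$-Lipschitz.

Now let $r_k\le R(z,w)<2r_k$, and condition on $f_k$. Suppose first that both $z$ and $w$ are at distance less than $s_k$ from $H_k$. Then $f_k$ has current greater than $2/3$ through $B(z,2s_k)$ and $B(w,2s_k)$, and both balls lie in $B(z,3r_k)$. By Corollary \ref{hot} (1), $|f_k(z)-f_k(w)|\ge20s_k$. So certainly
\begin{equation}\label{gain}
|f_{k+1}(z)-f_{k+1}(w)|\ge s_k/600.
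\end{equation}
In the other case we may assume $R(z,H_k)\ge s_k$. By Proposition \ref{zero}, with probability at least $1/12$ we have $\chi_k(z)=0$ and $\chi_k(w)=1$. Then \eqref{gain} holds for at least one of the two values of $\omega_k$. The later terms change the difference by at most $\sum_{l>k}s_l/600\le s_k/1200$. Therefore
\[\PP\bigl(|f^{(j)}(z)-f^{(j)}(w)|\ge s_k/1200\bigr)\ge1/24.\]

Every positive distance in $X$ lies in $[r_k,2r_k)$ for some $j$ and $k$. Regard $F(x)=(f^{(j)}(x))_{j=1}^L$ as an element of the $\ell^p$-sum of $L$ copies of $L^p(\PP)$. We have shown that
\[c\,R(x,y)\le\|F(x)-F(y)\|_p\le2L^{1/p}R(x,y)\]
with a universal constant $c>0$. Since $L=O(\log\log\lambda)$, the upper bound follows. A space with $n$ points is $n$-doubling, which gives the assertion for networks.

For optimality, consider the complete binary tree with $n$ vertices and unit conductances. Its resistance metric is its path metric, and it is $n$-doubling. Every embedding of it into $L^p$ has distortion at least $c_p(\log\log n)^{\min\{1/2,1/p\}}$, where $c_p>0$ \cite{Bou,Mat}.
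\end{proof}

\end{document}
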